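\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Star}{\operatorname{Star}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Intersection cohomology on convex bodies and its semicontinuity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Stanley \cite{S} attached to every $n$-dimensional convex polytope $Q$ the
integers $h_0(Q),\dots,h_n(Q)$ and their differences
$g_k(Q)=h_k(Q)-h_{k-1}(Q)$, $0\le k\le n/2$. Bressler and Lunts \cite{BL},
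and independently Barthel, Brasselet, Fieseler and Kaup \cite{BBFK},
constructed the intersection cohomology $IH(\Phi)$ of a complete fan and the
local intersection cohomology $IP(\sigma)$ of a cone, with no rationality
hypothesis. Karu \cite{K1} proved the Hard Lefschetz conjecture of \cite{BL}
(see also \cite{BL2}). It follows that the Poincar\'e polynomials $ih(\Phi)$
and $ip(\sigma)$ of these spaces are Stanley's $h$- and $g$-polynomials.
The theory yields three inequalities, each coefficient by coefficient:
\begin{enumerate}
\item $g(Q)\ge 0$ (Stanley's conjecture, \cite{K1});
\item $ih(\Psi)\ge ih(\Phi)$ if $\Psi$ subdivides $\Phi$ (the decomposition
theorem, \cite[Corollary 2.7]{BL});
\item $ip(\sigma)\ge ip(\tau)\,ip(\Star(\tau))$ for a face $\tau$ of $\sigma$
(Kalai's conjecture, \cite{BM}, \cite[Theorem 8.1]{BL}, \cite{Br}).
\end{enumerate}

In this paper we show that (2) and (3) belong to a general principle:
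intersection cohomology cannot grow in passing to a limit.

\begin{thm}\label{thm:polytopes}
Let $Q$ and $Q_1,Q_2,\dots$ be $n$-dimensional convex polytopes in $\bbR^n$,
and suppose that $Q_i\to Q$ in the Hausdorff metric. Then for all large $i$
\[
g_k(Q_i)\ge g_k(Q),\qquad 0\le k\le n/2 .
\]
\end{thm}

\begin{thm}\label{thm:fans}
Let $\Phi$ and $\Psi_1,\Psi_2,\dots$ be complete fans in $\bbR^n$, not
necessarily projective. Suppose that $\Phi$ has a subdivision each of whose
maximal cones is the limit of a sequence of cones $\sigma_i\in\Psi_i$. Then
$ih(\Psi_i)\ge ih(\Phi)$ for all large $i$.
\end{thm}

We assume no bound on the number of faces of $Q_i$ or $\Psi_i$, and no map
between the face posets. Vertices may collide and facets may merge at the
same time. Inequality (3) is the case of Theorem \ref{thm:polytopes} in which
the $Q_i$ are suitable projective images of one polytope. Inequality (2) is
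the case of a constant sequence in Theorem \ref{thm:fans}, and we use it in
the proof of that theorem.

Theorem \ref{thm:polytopes} comes from an extension of intersection
cohomology to {\em all convex bodies}. To a convex body $K$ of dimension $n$
we attach a graded Hilbert space $IH(K)$ with an operator $l$ of degree $2$.
We prove that
\begin{enumerate}
\item[(a)] $l^{j}:IH^{n-j}(K)\to IH^{n+j}(K)$ is an isomorphism for $j\ge0$;
\item[(b)] if $K$ is a polytope, then $IH(K)$ is isomorphic, as a graded
$\bbR[l]$-module, to the intersection cohomology of its normal fan;
\item[(c)] the dimensions of the primitive parts of $IH(K)$ are lower
semicontinuous functions of $K$.
\end{enumerate}

The closest earlier results are the following. The face numbers of a
polytope, and hence $g_1$, are lower semicontinuous by Eggleston, Gr\"unbaum
and Klee \cite{EGK}. For $k\ge2$ the number $g_k$ is a combination of flag
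numbers with coefficients of both signs, and we know of no earlier
semicontinuity theorem for it. Karu's relative Hard Lefschetz theorem
\cite{K2} (see also \cite{AHL}) gives the inequality of Theorem
\ref{thm:polytopes} when the fan over the faces of $Q_i$ subdivides the fan
over the faces of $Q$. The $g$-numbers of simplicial polytopes tending to a
smooth body are studied in \cite{ANS} and \cite{H}.

Our method is analytic and borrows from several sources. The metric is that
of Vinberg \cite{V}; its potential is the universal barrier of \cite{NN}.
K\"ahler manifolds were attached to convex sets by Gromov \cite{G1}, and the
two that we use form a semi-flat mirror pair as in Leung \cite{Le}. The main
input is Gromov's spectral gap theorem \cite{G2}, which goes back to Donnelly
and Fefferman \cite{DF}. The local computation of $L^2$ cohomology follows
the pattern of Cheeger \cite{C} and Zucker \cite{Z}.

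Here is the plan of the paper.
\begin{itemize}
\item Section \ref{sec:summary} describes the construction and states the
results about it.
\item In Section \ref{sec:metric} we put a canonical metric on a convex set.
\item In Section \ref{sec:kahler} we prove a uniform spectral gap and the
Hard Lefschetz theorem.
\item Section \ref{sec:semi} deduces semicontinuity from the gap.
\item In Section \ref{sec:local} we compute the cohomology near the vertex
of a cone.
\item In Section \ref{sec:global} we recover Stanley's recursion and prove
Theorems \ref{thm:polytopes} and \ref{thm:fans}.
\item Section \ref{sec:kalai} contains applications.
\end{itemize}

\section{Summary of methods and results}\label{sec:summary}

\subsection{Conventions}
Fans lie in a real vector space $V$ of dimension $n$, and their cones are
pointed. Convex bodies (compact convex sets with nonempty interior) lie in
$E=V^*$. Normal cones are inner normal cones. A sequence of closed convex
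cones {\em converges} if their intersections with a Euclidean unit ball
converge in the Hausdorff metric.

All our graded spaces live in even degrees. In a Poincar\'e polynomial the
coefficient of $t^k$ is the dimension in degree $2k$. By \cite[\S7]{BL} and
\cite{K1}, the polynomials $ih$ and $ip$ are determined by Stanley's
recursion. For a complete fan,
\begin{equation}\label{eq:ih}
ih(\Phi)=\sum_{\tau\in\Phi}(t-1)^{n-\dim\tau}\,ip(\tau).
\end{equation}
For the origin $ip=1$. For a cone $\sigma$ of dimension $c\ge1$,
\begin{equation}\label{eq:ip}
ip(\sigma)=\sum_{0\le k<c/2}(h_k-h_{k-1})t^k,
\quad\text{where}\quad
\sum_k h_kt^k=\sum_{\tau<\sigma}(t-1)^{c-1-\dim\tau}\,ip(\tau).
\end{equation}
If $\sigma$ is the cone over a polytope $Q$, then $h_k=h_k(Q)$ and
$ip(\sigma)=g(Q)$.

\subsection{The complex of a convex set}
A {\em domain} is a nonempty open convex set $\Omega\subset E$ which contains
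no line. Let $N_\Omega$ be the cone of affine functions on $E$ which are
nonnegative on $\Omega$. Put
\[
\varphi(y)=\log\int_{N_\Omega}e^{-f(y)}\,df,\qquad y\in\Omega .
\]
The Hessian $\gamma$ of $\varphi$ is a complete Riemannian metric on $\Omega$
(Lemma \ref{lem:metric}). At each point it gives inner products on the spaces
$\bigwedge^pE\otimes\bigwedge^qE^*$.

Fix $\xi\in V$. For a $q$-form $u$ on $\Omega$ with values in $\bigwedge^pE$
put
\[
\|u\|^2=\int_\Omega|u|_\gamma^2\,e^{\xi(y)}\,dy ,
\]
where $dy$ is {\em Lebesgue} measure. Let $\cC^{p,q}(\Omega,\xi)$ be the
space of forms $u$ such that $u$ and its distributional differential $du$
have finite norm. For each $p$ this is a complex. A closed form is
{\em harmonic} if it is orthogonal to the image of $d$. We write
$\cH^{p,q}(\Omega,\xi)$ for the space of harmonic forms and $\Pi$ for the
orthogonal projection onto it. This space vanishes unless $p=q$
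(Proposition \ref{prop:gap}).

\subsection{$IH$ and $IP$ of a convex body}
Let $e_j$ be a basis of $E$ and $y_j$ the dual coordinates. The operator
\[
l(v\otimes\alpha)=\sum_j(e_j\wedge v)\otimes(dy_j\wedge\alpha)
\]
depends neither on the basis nor on $\Omega$.

\begin{defn}
For a convex body $K$ put $IH^{2k}(K)=\cH^{k,k}(\Int K,0)$, and put
$IH^j(K)=0$ for odd $j$. For $0\le k\le n/2$ let $IP^{2k}(K)$ be the kernel
of $l^{n-2k+1}$ on $IH^{2k}(K)$, and let $IP^j(K)=0$ in all other degrees.
Denote the Poincar\'e polynomials by $ih(K)$ and $ip(K)$; the coefficient
$\infty$ is allowed.
\end{defn}

If $n=0$, then $K$ is a point and $IH(K)=\bbR$.

\begin{thm}[Hard Lefschetz]\label{thm:HL}
For every convex body $K$ the operator $l$ preserves $IH(K)$, and
$l^{n-2k}:IH^{2k}(K)\to IH^{2n-2k}(K)$ is an isomorphism for $0\le k\le n/2$.
\end{thm}

\begin{thm}\label{thm:compare}
If $K$ is a polytope with normal fan $\Phi_K$, then $ih(K)=ih(\Phi_K)$.
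\end{thm}

Statement (b) of the introduction follows, since $IH(\Phi_K)$ also satisfies
Hard Lefschetz \cite{K1}. We do not construct a canonical isomorphism.

\subsection{Degeneration and the decomposition theorem}

\begin{thm}\label{thm:decomp}
Let $K_i\to K$ be a convergent sequence of convex bodies in $E$. Then for
every $k$
\[
\liminf_i\ \dim IP^{2k}(K_i)\ \ge\ \dim IP^{2k}(K).
\]
If $IH(K)$ has finite dimension, for instance if $K$ is a polytope, then for
large $i$ it is isomorphic to a direct summand of the graded
$\bbR[l]$-module $IH(K_i)$.
\end{thm}

The reason is that $\cC^{\bullet,\bullet}(\Omega,0)$ is the torus invariant
part of the $L^2$ Dolbeault complex of two different K\"ahler manifolds. The
K\"ahler form of one of them acts as $l$. The K\"ahler form of the other has
a primitive bounded by $\sqrt{n+1}$, and this gives a spectral gap which
depends only on $n$. After a cutoff, a harmonic form on $K$ is almost
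harmonic on $K_i$. The gap forces a harmonic form to exist near it.

\subsection{Cones}
A complete fan need not come from a convex body, so we treat its maximal
cones one at a time. This is the purpose of the weight $e^\xi$. Let
$\sigma\subset V$ be a pointed polyhedral cone of dimension $n$, and let
$D_\sigma\subset E$ be the interior of the dual cone. Put
\[
ih(\sigma,\xi)=\sum_k\dim\cH^{k,k}(D_\sigma,\xi)\,t^k .
\]
Call $\xi$ {\em generic} for $\sigma$ if it lies in the span of no facet of
$\sigma$.

\begin{thm}\label{thm:cones}
If $\xi$ is generic for $\sigma$, then
\[
ih(\sigma,\xi)=\sum_{\substack{\tau\le\sigma\\ \xi\in\sigma+\Span\tau}}
(t-1)^{n-\dim\tau}\,ip(\tau).
\]
\end{thm}

The sum of these polynomials over the maximal cones of a complete fan $\Phi$
is $ih(\Phi)$, and each of them is lower semicontinuous in $\sigma$.

\section{Convex sets as Riemannian manifolds}\label{sec:metric}

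\subsection{The metric}
Let $\Omega$ be a domain and $N=N_\Omega$. The cone $N$ has dimension $n+1$,
because $\Omega$ contains no line. A point $y$ lies in $\Omega$ if and only
if $f(y)>0$ for all nonzero $f\in N$. Write $f'$ for the linear part of $f$,
and define a norm on $E$ by
\[
\|w\|_y=\sup_{0\ne f\in N}\frac{|f'(w)|}{f(y)} .
\]
If $\Omega$ is the interior of a polyhedron, it is enough to let $f$ run
over the equations of the facets.

\begin{lemma}\label{lem:metric}
The function $\varphi$ is smooth, and
\[
4^{-n-1}\|w\|_y^2\le\gamma_y(w,w)\le(n+1)(n+2)\|w\|_y^2,
\qquad |d\varphi|_\gamma^2\le n+1 .
\]
The metric $\gamma$ is complete.
\end{lemma}

\begin{proof}
For $y$ in a compact subset of $\Omega$ there is $a>0$ such that
$f(y)\ge a|f|$ on $N$. So we may differentiate under the integral sign.

Fix $y$ and $w$. The set $S=\{f\in N: f(y)=1\}$ is compact, convex and
$n$-dimensional. Give $N$ the probability measure proportional to
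$e^{-f(y)}df$, and write $f=Rf_0$ with $R>0$ and $f_0\in S$. Then $R$ and
$f_0$ are independent, $f_0$ is uniform on $S$, and
$\mathbf ER=n+1$, $\mathbf ER^2=(n+1)(n+2)$. Put $Z=f_0'(w)$. We have
$d\varphi(w)=-\mathbf E(RZ)=-(n+1)\mathbf EZ$ and
\[
\gamma_y(w,w)=\operatorname{Var}(RZ)
=(n+1)(n+2)\,\mathbf EZ^2-(n+1)^2(\mathbf EZ)^2 .
\]
Hence
\[
(n+1)\,\mathbf EZ^2\le\gamma_y(w,w)\le(n+1)(n+2)\,\mathbf EZ^2 ,
\]
and $d\varphi(w)^2\le(n+1)\gamma_y(w,w)$. The maximum of $|Z|$ is $\|w\|_y$;
suppose it is attained at $f_1\in S$. On the set $\frac34f_1+\frac14S$, which
has probability $4^{-n}$, we have $|Z|\ge\frac12\|w\|_y$. This proves the
inequalities.

The functions $\log f$, $0\ne f\in N$, are therefore Lipschitz for $\gamma$
with a common constant. So a metric ball around $y_0$ is contained, for some
$b>1$, in the set
\[
\{y\in E:\ b^{-1}f(y_0)\le f(y)\le b\,f(y_0)\ \text{ for all } f\in N\}.
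\]
This set is closed, bounded and contained in $\Omega$. Thus $\gamma$ is
complete.
\end{proof}

\subsection{Continuity}
We write $\Omega_i\to\Omega$ if the cones $N_{\Omega_i}$ converge to
$N_\Omega$. Two cases will be used. If $K_i\to K$ are convex bodies, then
$\Int K_i\to\Int K$, because duality of cones is continuous. If
$\sigma_i\to\sigma$ are pointed $n$-dimensional cones, then
$D_{\sigma_i}\to D_\sigma$, because $N_{D_\sigma}=\sigma\times\bbR_{\ge0}$.

\begin{lemma}\label{lem:cont}
Suppose that $\Omega_i\to\Omega$, and let $B\subset\Omega$ be compact. Then
$B\subset\Omega_i$ for large $i$, and $\gamma_i\to\gamma$ uniformly on $B$
with all derivatives.
\end{lemma}

\begin{proof}
There is $a>0$ such that $f(y)\ge a|f|$ for all $y\in B$, all large $i$ and
all $f\in N_{\Omega_i}$. In particular $B\subset\Omega_i$. The indicator
functions of the convex cones $N_{\Omega_i}$ converge almost everywhere to
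that of $N_\Omega$. Now apply dominated convergence to the integrals
$e^{\varphi_i}$ and to their derivatives.
\end{proof}

\section{The spectral gap and Hard Lefschetz}\label{sec:kahler}

\subsection{Complete K\"ahler manifolds}
We recall some standard facts (see \cite[Chapters VI and VIII]{D}). On a
complete K\"ahler manifold the Laplacian $\Delta$ is essentially self-adjoint
on smooth forms with compact support. Its closure is twice the Laplacian of
the $L^2$ Dolbeault complex. Multiplication by the K\"ahler form is a bounded
operator which commutes with $\Delta$, and hence with the projection onto
harmonic forms. We also need the following result.

\begin{thm}[{Gromov \cite[Theorem 1.4.A]{G2}}]\label{thm:gromov}
Let $Y$ be a complete K\"ahler manifold of complex dimension $n$ whose
K\"ahler form is $d\eta$, with $|\eta|\le b$ everywhere. Then every $L^2$
harmonic form of degree other than $n$ is zero. The spectrum of $\Delta$ on
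$L^2$ forms lies in $\{0\}\cup[\lambda,\infty)$, where $\lambda>0$ depends
only on $n$ and $b$.
\end{thm}

Below, $\varphi_j$ and $\varphi_{jk}$ are partial derivatives of $\varphi$,
and $(\varphi^{jk})$ is the inverse of the matrix $(\varphi_{jk})$.

\subsection{The tube}
Let $\delta$ be the formal adjoint of $d$ for the norm of
$\cC^{p,\bullet}(\Omega,\xi)$. A harmonic form satisfies $du=0$ and
$\delta u=0$, so it is smooth by elliptic regularity.

\begin{prop}\label{prop:gap}
There is $\lambda=\lambda(n)>0$ such that for every domain $\Omega$ and every
$\xi$:
\begin{enumerate}
\item $\cH^{p,q}(\Omega,\xi)=0$ for $p\ne q$;
\item the map $\cH^{p,q}(\Omega,\xi)\to H^q(\cC^{p,\bullet}(\Omega,\xi))$ is
an isomorphism;
\item $\|du\|^2+\|\delta u\|^2\ge\lambda\|u-\Pi u\|^2$ for every smooth form
$u$ with compact support.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a lattice $\Gamma\subset E$ with $\xi(\Gamma)\subset4\pi\bbZ$. Let
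$Y=\Omega\times(E/\Gamma)$, with complex coordinates $z_j=y_j+\sqrt{-1}\,x_j$
and the metric $\sum\varphi_{jk}(dy_j\,dy_k+dx_j\,dx_k)$. The projection to
$\Omega$ is a Riemannian submersion with compact fibers, so $Y$ is complete.
Its fundamental form is
\[
\sum\varphi_{jk}\,dy_j\wedge dx_k=d\eta,\qquad\eta=\sum\varphi_k\,dx_k .
\]
Thus $Y$ is K\"ahler, and $|\eta|^2=|d\varphi|^2_\gamma\le n+1$.

The function $e^{\xi(z)/2}$ is well defined and holomorphic on $Y$. For
$v\in\bigwedge^pE$ and $|J|=q$ consider the map
\[
v\otimes a(y)\,dy_J\ \longmapsto\
2^{-q/2}e^{\xi(z)/2}a(y)\,d\bar z_J\wedge
\iota_v(dz_1\wedge\dots\wedge dz_n).
\]
The volume form of $Y$ is $\det(\varphi_{jk})\,dy\,dx$, and
\[
|\iota_v(dz_1\wedge\dots\wedge dz_n)|^2
=2^{n-p}\,|v|^2_\gamma/\det(\varphi_{jk}).
\]
So the map is an isometry for the $L^2$ norms, up to a constant independent
of $q$. It carries $d$ to $\sqrt2\,\bar\partial$. After complexification its
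image consists of all $(n-p,q)$-forms on which the torus $E/\Gamma$ acts by
the character $e^{\sqrt{-1}\,\xi(x)/2}$.

Hence the complexification of $\cC^{p,\bullet}(\Omega,\xi)$ is an orthogonal
direct summand of the $L^2$ Dolbeault complex of $Y$, and its Laplacian
$dd^*+d^*d$ is the restriction of $\Delta$. Apply Theorem \ref{thm:gromov}.
The degree $n-p+q$ equals $n$ only if $p=q$, which gives (1). The gap in the
spectrum gives (3). It also shows that $d$ has closed range, which gives (2).
\end{proof}

\subsection{The dual torus fibration}

\begin{prop}\label{prop:lef}
Let $\xi=0$. Then $l$ is a bounded operator on square integrable forms, and
$l\,\Pi=\Pi\,l$.
\end{prop}

\begin{proof}
The operator $l$ commutes with $GL(E)$. So its pointwise norm is the same for
all inner products on $E$, and $l$ is bounded.

Let $X=\Omega\times(\bbR/\bbZ)^n$, with local complex coordinates
$w_j=\varphi_j(y)+\sqrt{-1}\,\theta_j$ and the metric
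\[
\sum\varphi_{jk}\,dy_j\,dy_k+\sum\varphi^{jk}\,d\theta_j\,d\theta_k
=\sum\varphi^{jk}(d\varphi_j\,d\varphi_k+d\theta_j\,d\theta_k).
\]
This metric is complete for the same reason as before. Its fundamental form
\[
\omega=\frac{\sqrt{-1}}2\sum\varphi^{jk}\,dw_j\wedge d\bar w_k
=\sum dy_k\wedge d\theta_k
\]
is closed, and its volume form is $dy\,d\theta$. Consider the map
\[
e_I\otimes a(y)\,d\varphi_J\ \longmapsto\ a(y)\,d\bar w_J\wedge dw_I .
\]
The Gram matrices of the $e_j$ and of the $d\varphi_j$ both equal
$(\varphi_{jk})$, and that of the $dw_j$ is $(2\varphi_{jk})$. So the map is
an isometry up to a constant in each bidegree, and it carries $d$ to
$2\bar\partial$. It identifies the complexification of
$\cC^{p,\bullet}(\Omega,0)$ with the torus invariant part of the $L^2$
Dolbeault complex of $X$. Hence it carries $\Pi$ to the harmonic projection
of $X$. Since $dy_j=\sum_k\varphi^{jk}d\varphi_k$, in each bidegree it
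carries $l$ to a nonzero constant times multiplication by $\omega$. The
latter commutes with the harmonic projection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
By the Lefschetz theorem of Hermitian linear algebra, applied at a point of
$X$, the map
\[
l^{n-2k}:\ {\textstyle\bigwedge^k}E\otimes{\textstyle\bigwedge^k}E^*
\longrightarrow
{\textstyle\bigwedge^{n-k}}E\otimes{\textstyle\bigwedge^{n-k}}E^*
\]
is an isomorphism. Its inverse commutes with $GL(E)$, and so has constant
pointwise norm. Thus $l^{n-2k}$ is an isomorphism between the spaces of
square integrable forms of these two types. It commutes with $\Pi$, so it
restricts to an isomorphism of the harmonic subspaces.
\end{proof}

As usual, Theorem \ref{thm:HL} implies the Lefschetz decomposition
\begin{equation}\label{eq:lefdec}
IH(K)=\bigoplus_{0\le k\le n/2}IP^{2k}(K)\otimes\bbR[l]/(l^{n-2k+1}).
\end{equation}

\section{Semicontinuity}\label{sec:semi}

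\begin{prop}\label{prop:semi}
Suppose that $\Omega_i\to\Omega$. Fix $\xi$, and let $\Pi_i$ be the harmonic
projection for $(\Omega_i,\xi)$. Let $U$ be a finite dimensional subspace of
$\bigoplus_k\cH^{k,k}(\Omega,\xi)$. Then there is a smooth function $\chi$
with compact support in $\Omega$ such that the map
\[
j_i:U\longrightarrow\bigoplus_k\cH^{k,k}(\Omega_i,\xi),
\qquad j_i(u)=\Pi_i(\chi u),
\]
is injective for all large $i$.
\end{prop}

\begin{proof}
Let $\lambda$ be as in Proposition \ref{prop:gap}. Since $\gamma$ is
complete, there are smooth functions $0\le\chi\le1$ with compact support
which equal $1$ on any prescribed compact set and satisfy
$|d\chi|_\gamma^2\le\lambda/8$. Since $U$ has finite dimension, we can choose
one such that $\|\chi u\|^2\ge\frac12\|u\|^2$ for all $u\in U$.

For $u\in U$ we have $d(\chi u)=d\chi\wedge u$ and
$\delta(\chi u)=-\iota_{\nabla\chi}u$. Hence
\[
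\|d(\chi u)\|^2+\|\delta(\chi u)\|^2\le\tfrac14\lambda\|u\|^2 ,
\]
and the quadratic form
\[
q(u)=\lambda\|\chi u\|^2-\|d(\chi u)\|^2-\|\delta(\chi u)\|^2
\]
is positive definite on $U$.

For large $i$ the support of $\chi$ lies in $\Omega_i$. Define $q_i$ by the
same formula, using the norm and the operator $\delta$ of $(\Omega_i,\xi)$.
This involves only $\gamma_i$ and its first derivatives on the support of
$\chi$. By Lemma \ref{lem:cont} we have $q_i\to q$, so $q_i$ is positive
definite on $U$ for large $i$. If $j_i(u)=0$, then Proposition
\ref{prop:gap}(3) for $\Omega_i$ gives $q_i(u)\le0$. Therefore $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
Take $\xi=0$. The operator $l$ does not depend on the domain. It commutes
with multiplication by $\chi$ and, by Proposition \ref{prop:lef}, with
$\Pi_i$. So $u\mapsto\Pi_i(\chi u)$ is a homomorphism of graded
$\bbR[l]$-modules, and it maps $IP^{2k}(K)$ into $IP^{2k}(K_i)$. The
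inequality follows from Proposition \ref{prop:semi}, applied to finite
dimensional subspaces of $IP^{2k}(K)$.

If $IH(K)$ has finite dimension, take $U=IH(K)$. Choose a complement to
$j_i(IP^{2k}(K))$ in $IP^{2k}(K_i)$ for each $k$. By \eqref{eq:lefdec} these
complements generate a submodule complementary to $j_i(IH(K))$.
\end{proof}

\section{Local intersection cohomology}\label{sec:local}

\subsection{Cylinders}
Let $M$ be a Riemannian manifold with a smooth positive measure. Let $W$ be a
finite dimensional vector space with an inner product which depends
continuously on the point of $M$. Denote by $\cC(M;W)$ the complex of
$W$-valued forms $u$ such that $u$ and $du$ are square integrable, and by
$H^\bullet(M;W)$ its cohomology. The complex does not change if the metric,
the measure and the inner product are replaced by comparable ones. Here
{\em comparable}, written $\asymp$, means equal up to factors bounded above
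and below by positive constants.

Let $J$ be an open interval with coordinate $s$, and let $\rho$ be a smooth
positive function on $\overline J\times M$. Give $J\times M$ the product
metric, the product measure multiplied by $\rho$, and the inner product on
$W$ pulled back from $M$. Let $\pi:J\times M\to M$ be the projection.

\begin{lemma}\label{lem:cyl}
Let $a>0$.
\begin{enumerate}
\item Suppose that $J$ is bounded and $\rho=1$, or that $J=(s_0,\infty)$,
$\rho$ depends only on $s$, and $\partial_s\log\rho\le-a$. Then
$\pi^*:H^\bullet(M;W)\to H^\bullet(J\times M;W)$ is an isomorphism.
\item If $J=(s_0,\infty)$ and $\partial_s\log\rho\ge a$, then
$H^\bullet(J\times M;W)=0$.
\item If $J=(s_0,\infty)$, $\rho=1$ and $H^\bullet(M;W)=0$, then
$H^\bullet(J\times M;W)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=\alpha(s)+ds\wedge\beta(s)$. The homotopy formulas in (1) and (2)
are the usual ones for smooth forms. By mollification they remain valid when
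$u$ and $du$ are locally integrable.

(1) Choose $\vartheta\in C_c^\infty(J)$ with integral $1$, and put
\[
Pu=\int_J\vartheta(s)\alpha(s)\,ds,\qquad
(Tu)(s)=\int_J\vartheta(s')\Big(\int_{s'}^s\beta(r)\,dr\Big)ds' .
\]
Then $P$ commutes with $d$, $P\pi^*=1$ and $dT+Td=1-\pi^*P$. It remains to
check that these operators are bounded. This is clear for $P$, and it holds
for $\pi^*$ because $\rho$ is integrable. We have $Tu=(1-\pi^*P)I\beta$,
where $I\beta$ is the integral of $\beta$ from the left end of $J$ to $s$.
If $J$ is bounded, so is $I$. In the other case
\[
\rho(s)^{1/2}\|I\beta(s)\|\le
\int_{s_0}^s e^{-a(s-r)/2}\,\rho(r)^{1/2}\|\beta(r)\|\,dr ,
\]
and $I$ is bounded by Young's inequality.

(2) Let $T_b$ be the translation $s\mapsto s+b$, $b\ge0$. If $du=0$, then
\begin{equation}\label{eq:cartan}
T_b^*u-u=d\int_0^bT_r^*\beta\,dr .
\end{equation}
The hypothesis gives $\|T_b^*\|\le e^{-ab/2}$. Letting $b\to\infty$, we see
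that $u$ is the differential of the square integrable form
$-\int_0^\infty T_r^*\beta\,dr$.

(3) Since $\cC(M;W)$ is acyclic, the closed operator $d_M$ maps the part of
its domain orthogonal to $\ker d_M$ bijectively onto $\ker d_M$. Let $h$ be
the orthogonal projection onto $\ker d_M$ followed by the inverse of this
map. It is bounded by the closed graph theorem, and $d_Mh+hd_M=1$ on
$\cC(M;W)$. Put $Tu=h\alpha-ds\wedge h\beta$.

Suppose that $u$ is closed and is a smooth function of $s$ with values in
$L^2$ forms on $M$. Then $d_M\alpha=0$ and $d_M\beta=\partial_s\alpha$, so
\[
dTu=d_Mh\alpha+ds\wedge(h\,d_M\beta+d_Mh\beta)=u .
\]
Any closed $u$ is an $L^2$ limit of such forms, obtained by averaging
$T_b^*u$ over small $b>0$ against a smooth density. Since $T$ is bounded and
$d$ is closed, $dTu=u$ in general.
\end{proof}

\subsection{The global-local formula}
Let $E'$ be a vector space of dimension $c\ge1$, and let $r$ be a nonzero
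linear function on it. Let $K$ be a convex body in the hyperplane $\{r=1\}$,
and let $D$ be the open cone over $\Int K$. Give
$D^\epsilon=D\cap\{r<\epsilon\}$ Lebesgue measure and the metric of the
domain $D$. This metric also defines the inner products on $\bigwedge^pE'$.

\begin{prop}\label{prop:cone}
We have
\[
H^q(D^\epsilon;{\textstyle\bigwedge^p}E')\cong
\begin{cases} IP^{2p}(K)&\text{if }q=p,\\ 0&\text{otherwise.}\end{cases}
\]
Restriction from $D^\epsilon$ to $D^{\epsilon'}$, $\epsilon'<\epsilon$,
induces an isomorphism in cohomology.
\end{prop}

\begin{proof}
By Lemma \ref{lem:metric} we may compute with the norms $\|\cdot\|_y$. In the
supremum which defines the norm of $D$ it is enough to use linear functions.
So $\|w\|_{by}=b^{-1}\|w\|_y$ for $b>0$. Let $E_0=\ker r$ and $y\in\Int K$.
The restriction of $\|\cdot\|_y$ to $E_0$ is the norm of the domain $\Int K$.
Moreover $\|y\|_y=1$ and $|r(w)|\le\|w\|_y$. It follows that
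\begin{equation}\label{eq:split}
\|by+w_0\|_y\asymp|b|+\|w_0\|_y,\qquad b\in\bbR,\ w_0\in E_0 .
\end{equation}

Parametrize $D^\epsilon$ by $(s,y)\mapsto e^{-s}y$, where $s>-\log\epsilon$
and $y\in\Int K$. By \eqref{eq:split} the metric is comparable to the product
metric. Lebesgue measure is proportional to $e^{-cs}ds\,dy$. The squared norm
of $v\in\bigwedge^pE'$ at $e^{-s}y$ is $e^{2ps}$ times its squared norm at
$y$. So we are in the setting of Lemma \ref{lem:cyl}, with
\[
M=\Int K,\qquad W={\textstyle\bigwedge^p}E',\qquad\rho=e^{(2p-c)s}.
\]

We now compute $H^\bullet(M;W)$. A $W$-valued form on $M$ can be written
uniquely as $u=u_1+y\wedge u_2$, where $u_1$ takes values in $\bigwedge^pE_0$
and $u_2$ in $\bigwedge^{p-1}E_0$. By \eqref{eq:split} we have
$|u|\asymp|u_1|+|u_2|$. Also
\[
du=(du_1+l\,u_2)+y\wedge du_2 .
\]
Since $l$ is bounded, we obtain a short exact sequence of complexes
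\[
0\to\cC^{p,\bullet}(\Int K,0)\to\cC(M;W)\to\cC^{p-1,\bullet}(\Int K,0)\to0
\]
whose connecting homomorphism is $l$. By Proposition \ref{prop:gap}, the
spaces $H^{p-1}(M;W)$ and $H^p(M;W)$ are the kernel and the cokernel of
\[
l:IH^{2p-2}(K)\longrightarrow IH^{2p}(K),
\]
and the remaining cohomology vanishes. Since $\dim K=c-1$, Theorem
\ref{thm:HL} shows that this map is injective with cokernel $IP^{2p}(K)$ if
$2p<c$, and is bijective if $2p=c$.

For $2p<c$ the proposition now follows from Lemma \ref{lem:cyl}(1), as
$\pi^*$ commutes with restriction. For $2p\ge c$ we have $IP^{2p}(K)=0$ by
definition. The cohomology of $D^\epsilon$ vanishes too, by Lemma
\ref{lem:cyl}(3) if $2p=c$ and by Lemma \ref{lem:cyl}(2) if $2p>c$.
\end{proof}

\section{Polytopes and fans}\label{sec:global}

In this section $P\subset E$ is either an $n$-dimensional polytope, with
$\xi=0$, or the closure of $D_\sigma$, with $\xi$ generic for $\sigma$. Put
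$\Omega=\Int P$. For a nonempty face $F$ of $P$ let $\tau_F$ be its normal
cone, so that $\dim\tau_F=n-\dim F$.

\subsection{A complex of sheaves}
If $P$ is a polytope, put $\widehat P=P$. If $P$ is a cone, choose $r$ in the
interior of $\sigma$ and embed $P$ in the pyramid
$\widehat P=P\cap\{r\le1\}$ by $y\mapsto y/(1+r(y))$. The points of
$\widehat P$ outside the image correspond to the rays in $P$. We call them
the points at infinity.

Smooth functions on $\widehat P$ have bounded differentials for the metric
$\gamma$. Indeed, it is enough to check this for the functions $f$ in the
first case and $f/(1+r)$ in the second, where $f\in N_\Omega$. These
functions are bounded, and so are $|d\log f|_\gamma$ and
$|d\log(1+r)|_\gamma$.

To an open set $U\subset\widehat P$ assign the complex of
$\bigwedge^pE$-valued forms on $U\cap\Omega$ which, together with their
differentials, have finite norm near each point of $U$. This defines a
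complex of sheaves $\mathcal F^p$ on $\widehat P$. Its terms are modules over
the smooth functions, so they are fine. Since $\widehat P$ is compact, its
complex of global sections is $\cC^{p,\bullet}(\Omega,\xi)$.

For $x\in\widehat P$ put
\[
e(x)=\sum_{p,q}(-1)^{p+q}\dim H^q(\mathcal F^p_x)\,t^p .
\]
We shall stratify $\widehat P$ by finitely many relatively open convex cells
$S$, on each of which the cohomology sheaves of $\mathcal F^p$ are locally
constant of finite rank. Then the hypercohomology has finite dimension, and
its Euler characteristic is the sum of the compactly supported Euler
characteristics over the cells. By Proposition \ref{prop:gap} this gives
\begin{equation}\label{eq:euler}
\sum_k\dim\cH^{k,k}(\Omega,\xi)\,t^k=\sum_S(-1)^{\dim S}e(x_S),
\qquad x_S\in S .
\end{equation}

\subsection{The local-global formula for polytopes}

\begin{lemma}\label{lem:finite}
Assume Theorem \ref{thm:compare} in dimensions less than $n$. On the relative
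interior of a face $F$ of $P$ the cohomology sheaves of $\mathcal F^p$ are
locally constant of finite rank, and
\[
e(x)=(1-t)^{\dim F}\,ip(\tau_F).
\]
\end{lemma}

\begin{proof}
Let $E_F$ be the linear subspace parallel to $F$, and choose a complement
$E'$, of dimension $c=\dim\tau_F$. If $c=0$, then $x$ is an interior point and
the claim follows from Lemma \ref{lem:cyl}(1), applied to small boxes around
$x$. So let $c\ge1$. Identify $E'$ with the dual of $\Span\tau_F$. Let
$D\subset E'$ be the interior of the cone dual to $\tau_F$, and let $K$ be a
compact cross-section of its closure.

The point $x$ has a basis of neighborhoods whose intersections with $\Omega$
are the sets $x+(B\times D^\epsilon)$, where $B\subset E_F$ is a small open
box. Consider the formula for $\|\cdot\|_y$ on such a set. The facets which
contain $F$ contribute the norm of $D$, and this norm dominates a Euclidean
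norm on $E'$. The equations of the other facets have values bounded above and
away from zero. Their linear parts separate the points of $E_F$, because $F$
contains no line. Therefore
\begin{equation}\label{eq:product}
\|w_F+w'\|_y\asymp|w_F|+\|w'\|_{y'},\qquad w_F\in E_F,\ w'\in E',
\end{equation}
where $y'\in D^\epsilon$ is the second component of $y-x$. Also
$e^\xi\asymp1$ on this set.

By \eqref{eq:product} the complex splits according to the decomposition
$\bigwedge^pE=\bigoplus_j\bigwedge^{p-j}E_F\otimes\bigwedge^jE'$. Lemma
\ref{lem:cyl}(1), applied to each side of $B$, and Proposition
\ref{prop:cone} give
\[
H^q(B\times D^\epsilon;{\textstyle\bigwedge^p}E)\cong
{\textstyle\bigwedge^{p-q}}E_F\otimes IP^{2q}(K).
\]
Restriction to any smaller box and smaller $\epsilon$ is an isomorphism. So
this is the cohomology of the stalk at every point of $x+B$, and the
cohomology sheaves are locally constant. Summing over $p$ and $q$ gives
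$e(x)=(1-t)^{\dim F}ip(K)$.

The polytope $K$ has dimension $c-1<n$. Its normal cones correspond to the
proper faces of $\tau_F$ and are linearly isomorphic to them. By the
assumption and \eqref{eq:ih}, $ih(K)$ is the polynomial $\sum h_kt^k$ which
appears in \eqref{eq:ip} for the cone $\tau_F$. By \eqref{eq:lefdec} it
follows that $ip(K)=ip(\tau_F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
We use induction on $n$, the case $n=0$ being clear. Stratify $P=K$ by the
relative interiors of its faces. By \eqref{eq:euler}, Lemma \ref{lem:finite}
and \eqref{eq:ih},
\[
ih(K)=\sum_F(t-1)^{\dim F}ip(\tau_F)=ih(\Phi_K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytopes}]
Place the origin in the interior of $Q$. It then lies in the interior of
$Q_i$ for large $i$, and the polar polytopes $K_i$ converge to the polar $K$
of $Q$. Up to sign, the normal fan of $K$ is the fan over the proper faces of
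$Q$. So $ih(K)=h(Q)$ by Theorem \ref{thm:compare}, and $ip(K)=g(Q)$ by
\eqref{eq:lefdec}. Likewise $ip(K_i)=g(Q_i)$. Now apply Theorem
\ref{thm:decomp}.
\end{proof}

\begin{remark}
This argument uses $ih$ and $ip$ only through the recursion \eqref{eq:ih},
\eqref{eq:ip}. So the proof of Theorem \ref{thm:polytopes} does not depend on
\cite{K1}, and it shows along the way that $g(Q)\ge0$.
\end{remark}

\subsection{The local-global formula for cones}
Let $P$ be the closure of $D_\sigma$. Genericity of $\xi$ means that $\xi$
does not vanish on any edge of $P$.

\begin{lemma}\label{lem:infinity}
Let $x$ be a point at infinity, given by a ray in the relative interior of a
face $F\ne\{0\}$. If $\xi\ge0$ on this ray, then $\mathcal F^p_x$ is acyclic.
On the set of such rays with $\xi<0$, the cohomology sheaves of
$\mathcal F^p$ are locally constant of finite rank, and
$e(x)=(1-t)^{\dim F}ip(\tau_F)$.
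\end{lemma}

\begin{proof}
Put $m=\dim F$ and keep the notation of the previous proof; if $F=P$, let
$D^\epsilon$ be a point. Since $\xi$ is nonzero on $E_F$, we may take
$E'\subset\ker\xi$. Choose coordinates $y_1,\dots,y_m$ on $E_F$ in which the
ray is spanned by $(1,0,\dots,0)$. We can arrange that $\xi=\pm y_1$ if $\xi$
is nonzero on the ray, and that $\xi=y_2$ otherwise.

A basis of neighborhoods of $x$ meets $\Omega$ in the sets
\[
\{\,e^s(1,b,y'):\ s>s_0,\ b\in B,\ y'\in D^\epsilon\,\},
\]
where $B$ is a small open box around $0$ in $\bbR^{m-1}$, with coordinates
$b_2,\dots,b_m$. At the points $(1,b,y')$ we have \eqref{eq:product}, and
$\|y'\|_{y'}\le1$. Since dilations are isometries, it follows that the metric
is comparable to the product metric on $(s_0,\infty)\times B\times
D^\epsilon$. Lebesgue measure is proportional to $e^{ns}ds\,db\,dy'$, and
squared norms on $\bigwedge^pE$ scale by $e^{-2ps}$. So we are in the setting
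of Lemma \ref{lem:cyl}, with $M=B\times D^\epsilon$ and
\[
\log\rho=(n-2p)s+\xi,\qquad\text{where }\ \xi=-e^s,\ \ e^s,\ \text{ or }\
b_2e^s .
\]
We take $s_0$ large.

If $\xi=-e^s$, Lemma \ref{lem:cyl}(1) applies. The cohomology is that of
$B\times D^\epsilon$, which is computed exactly as in Lemma \ref{lem:finite}.
It does not change when $B$, $\epsilon$ and the interval $(s_0,\infty)$
shrink. This proves the second assertion.

If $\xi=e^s$, the cohomology vanishes by Lemma \ref{lem:cyl}(2).

Let $\xi=b_2e^s$. Take a closed form $u$ of finite norm on one of our
neighborhoods. Choose $\kappa>0$ so that the range of $b_2$ contains
$(-3\kappa,3\kappa)$. Let $U$ and $U'$ be the parts of the neighborhood where
$|b_2|<\kappa$ and $\kappa<b_2<3\kappa$ respectively. After increasing $s_0$
we have $\partial_s\log\rho\ge1$ on $U'$, so $u|_{U'}$ is exact by Lemma
\ref{lem:cyl}(2). The weight $\rho$ increases with $b_2$. Hence pullback to
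$U$ by the translations $b_2\mapsto b_2+a$, $0\le a\le2\kappa$, has norm at
most $1$. By \eqref{eq:cartan}, applied in the variable $b_2$, the form
$u|_U$ is cohomologous to the pullback of $u|_{U'}$. So $u|_U$ is exact, and
the stalk is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Stratify $\widehat P$ by the relative interiors of the faces $F$ of $P$ and,
for each $F\ne\{0\}$, by the sets of rays in the relative interior of $F$ on
which $\xi$ is negative, zero or positive. The first of these three sets is
nonempty exactly when $\xi$ takes a negative value on $F$. In that case it is
a cell of dimension $\dim F-1$, and by Lemmas \ref{lem:finite} and
\ref{lem:infinity} its term in \eqref{eq:euler} cancels the term of $F$. The
other cells at infinity contribute nothing. Thus
\[
ih(\sigma,\xi)=\sum_{F:\ \xi|_F\ge0}(t-1)^{\dim F}ip(\tau_F).
\]
The normal cones $\tau_F$ are the faces of $\sigma$, and the cone dual to $F$
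is $\sigma+\Span\tau_F$. This gives the stated formula.
\end{proof}

\subsection{Complete fans}

\begin{proof}[Proof of Theorem \ref{thm:fans}]
By \cite[Corollary 2.7]{BL}, which is inequality (2) of the introduction, we
may replace $\Phi$ by the given subdivision. Choose $\xi$ outside the spans
of all $(n-1)$-dimensional cones of $\Phi$ and of the $\Psi_i$. These spans
form a countable family of hyperplanes.

For $\tau\in\Phi$, the vector $\xi$ lies in $\sigma+\Span\tau$ for exactly
one maximal cone $\sigma\ge\tau$, because the star of $\tau$ projects to a
complete fan in $V/\Span\tau$. So Theorem \ref{thm:cones} and \eqref{eq:ih}
give
\[
ih(\Phi)=\sum_{\sigma\in\Phi,\ \dim\sigma=n}ih(\sigma,\xi),
\]
and the same holds for each $\Psi_i$. All the summands have nonnegative
coefficients.

Let $\sigma$ be a maximal cone of $\Phi$, and let $\sigma_i\in\Psi_i$
converge to it. For large $i$ the cone $\sigma_i$ has dimension $n$, and
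different $\sigma$ give different $\sigma_i$. Since
$D_{\sigma_i}\to D_\sigma$, Proposition \ref{prop:semi} gives
$ih(\sigma_i,\xi)\ge ih(\sigma,\xi)$ for large $i$. Summing over $\sigma$
proves the theorem.
\end{proof}

\begin{remark}
For fans which are not projective we obtain semicontinuity of the Betti
numbers, but not of their successive differences. Our method does not decide
whether $ih(\Phi)$ is unimodal for every complete fan.
\end{remark}

\section{Kalai type inequalities}\label{sec:kalai}

Stanley's polynomials depend only on the face lattice. So Theorem
\ref{thm:polytopes} gives an inequality for every way in which a
combinatorial type can degenerate.

\begin{cor}\label{cor:types}
Let $Q$ and $Q_0$ be $n$-dimensional polytopes. If $Q_0$ is a limit of
polytopes combinatorially equivalent to $Q$, then $g(Q)\ge g(Q_0)$.
\end{cor}

The dimensions must be equal, here and in Theorem \ref{thm:polytopes}. Indeed,
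every polytope is a projection of a simplex, hence a limit of simplices of
possibly larger dimension, and a simplex has $g=1$.

Let us see how Kalai's inequality arises. Let $\tau$ be a face of an
$n$-dimensional cone $\sigma$, and write $V=\Span\tau\oplus V'$. Let
$A_\epsilon$ act by $\epsilon>0$ on $\Span\tau$ and by $1$ on $V'$. It fixes
the edges of $\tau$. As $\epsilon\to0$, it carries each other edge of
$\sigma$ towards its projection to $V'$. So $A_\epsilon\sigma$ converges to
the pointed $n$-dimensional cone $\tau\times\bar\sigma$, where $\bar\sigma$
is the projection of $\sigma$ to $V'$. Apply Corollary \ref{cor:types} to
cross-sections of these cones. Since $ip$ is multiplicative on products of
cones (see \cite{BM}) and $ip(\bar\sigma)=ip(\Star(\tau))$, we recover
\[
ip(\sigma)\ge ip(\tau\times\bar\sigma)=ip(\tau)\,ip(\Star(\tau)).
\]

Degenerations which do not come from linear maps give further inequalities.
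Here is one.

\begin{cor}
Let $Q$ and $R$ be polytopes in $\bbR^n$, with $\dim Q=n$. Then their
Minkowski sum satisfies
\[
g(Q+R)\ge g(Q).
\]
\end{cor}

\begin{proof}
The polytopes $Q+\epsilon R$, $\epsilon>0$, all have the same normal fan, and
they converge to $Q$ as $\epsilon\to0$. Apply Corollary \ref{cor:types}.
\end{proof}

The corresponding inequality for the polar polytopes follows in the same way.
That one concerns a subdivision of fans, and is also a consequence of
\cite{K2}.

\begin{thebibliography}{BBFK}

\bibitem[ANS]{ANS} K.~Adiprasito, E.~Nevo, J.~A.~Samper, {\em A geometric
lower bound theorem}, Geom. Funct. Anal. 26 (2016).

\bibitem[AHL]{AHL} O.~Amini, J.~Huh, M.~Larson, {\em A decomposition theorem
for Lefschetz modules}, arXiv:2511.02026.

\bibitem[BBFK]{BBFK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, L.~Kaup,
{\em Combinatorial intersection cohomology for fans}, Tohoku Math. J. 54
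(2002).

\bibitem[Br]{Br} T.~Braden, {\em Remarks on the combinatorial intersection
cohomology of fans}, Pure Appl. Math. Q. 2 (2006).

\bibitem[BM]{BM} T.~Braden, R.~MacPherson, {\em Intersection homology of
toric varieties and a conjecture of Kalai}, Comment. Math. Helv. 74 (1999).

\bibitem[BL]{BL} P.~Bressler, V.~A.~Lunts, {\em Intersection cohomology on
nonrational polytopes}, arXiv:math/0002006.

\bibitem[BL2]{BL2} P.~Bressler, V.~A.~Lunts, {\em Hard Lefschetz theorem and
Hodge--Riemann relations for intersection cohomology of nonrational
polytopes}, Indiana Univ. Math. J. 54 (2005).

\bibitem[C]{C} J.~Cheeger, {\em On the Hodge theory of Riemannian
pseudomanifolds}, Proc. Sympos. Pure Math. 36, Amer. Math. Soc., 1980.

\bibitem[D]{D} J.-P.~Demailly, {\em Complex analytic and differential
geometry}, Institut Fourier, 2012.

\bibitem[DF]{DF} H.~Donnelly, C.~Fefferman, {\em $L^2$-cohomology and index
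theorem for the Bergman metric}, Ann. of Math. 118 (1983).

\bibitem[EGK]{EGK} H.~G.~Eggleston, B.~Gr\"unbaum, V.~Klee, {\em Some
semicontinuity theorems for convex polytopes and cell-complexes}, Comment.
Math. Helv. 39 (1964).

\bibitem[G1]{G1} M.~Gromov, {\em Convex sets and K\"ahler manifolds}, in:
Advances in differential geometry and topology, World Scientific, 1990.

\bibitem[G2]{G2} M.~Gromov, {\em K\"ahler hyperbolicity and $L_2$-Hodge
theory}, J. Differential Geom. 33 (1991).

\bibitem[H]{H} J.~Hakavuori, {\em The $g$-theorem in smooth approximation},
arXiv:2609.24790.

\bibitem[K1]{K1} K.~Karu, {\em Hard Lefschetz theorem for nonrational
polytopes}, Invent. Math. 157 (2004).

\bibitem[K2]{K2} K.~Karu, {\em Relative hard Lefschetz theorem for fans},
Adv. Math. 347 (2019).

\bibitem[Le]{Le} N.~C.~Leung, {\em Mirror symmetry without corrections},
Comm. Anal. Geom. 13 (2005).

\bibitem[NN]{NN} Yu.~Nesterov, A.~Nemirovskii, {\em Interior-point polynomial
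algorithms in convex programming}, SIAM, 1994.

\bibitem[S]{S} R.~Stanley, {\em Generalized $H$-vectors, intersection
cohomology of toric varieties, and related results}, Adv. Stud. Pure Math. 11
(1987), 187--213.

\bibitem[V]{V} E.~B.~Vinberg, {\em The theory of convex homogeneous cones},
Trans. Moscow Math. Soc. 12 (1963).

\bibitem[Z]{Z} S.~Zucker, {\em $L_2$ cohomology of warped products and
arithmetic groups}, Invent. Math. 70 (1982).

\end{thebibliography}

\end{document}
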